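\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newenvironment{claim}[1]{\par\medskip\textbf{#1.}\enspace\slshape}{\par\medskip}

\begin{document}

\begin{center}\Large\bfseries
Runge approximation by tori of constant mean curvature
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textbf{Abstract.}
A conformal immersion into $\R^3$ with mean curvature $1$ and Hopf differential $dz^2$, defined on a plane open set with simply connected components, is shown to be a limit of closed tori of mean curvature $1$. The same holds for every constant mean curvature in the $3$-sphere, including zero. As a consequence, isolated umbilics are the only local obstruction to approximation by constant mean curvature tori in $\R^3$, and finitely many patches in arbitrary positions are approximated by a single torus.

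\textbf{MSC 2020.} \textit{53A10}, \textit{53C42}, 30E10, 37K20, 37K25

\textbf{Keywords.} constant mean curvature; torus; Runge approximation; Riccati equation; finite type; spectral curve; Lawson correspondence.
\end{quote}

\section{Introduction}

The transformations of an integrable class of surfaces produce local solutions in abundance, while the conditions for a solution to close up are severe. In the theory of Burstall, Hertrich-Jeromin, M\"uller and Rossman \cite{bjmr}, any polarized curve generates semi-discrete isothermic surfaces by repeated solution of a Riccati equation, and constant mean curvature amounts to a linear conserved quantity of a loop of flat connections. The transformations, however, are established for surfaces without cycles. Closing conditions for such curves and nets have since been studied in \cite{clo} and \cite{lpr}; for smooth isothermic surfaces they are the key to the compact Bonnet pairs of \cite{bhs}.

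The classical example is that of smooth surfaces of constant mean curvature (cmc). Locally these depend on free holomorphic data, cf \cite{dpw}, yet no closed one in $\R^3$ other than the round sphere was known before Wente's tori \cite{we}. Every cmc torus is of finite type, that is, it comes from an algebraic spectral curve, see \cite{pist}, \cite{bo} and \cite{hi}; in $\R^3$ every genus $g\geq2$ of this curve occurs, see \cite{ekt} and \cite{ja}. Carberry and Schmidt examined how common tori are among the surfaces of a fixed spectral genus. In $S^3$ the spectral curves of tori are dense \cite{cs1}. In $\R^3$ they are confined to a proper subvariety, since the translational periods have to vanish \cite{cs2}.

The purpose of this text is to answer the same question with no bound on the spectral genus and no assumption of finite type. The Hopf differential of a cmc torus is a non-zero constant multiple of $dz^2$ in the flat coordinate. We prove in Thm 3.7 that, up to an arbitrarily small error, closing up imposes no other condition on a simply connected piece:

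\begin{quote}\slshape
Let $\Omega\subset\C$ be open with simply connected components, and let $f:\Omega\to\R^3$ be a conformal immersion with mean curvature $1$ and Hopf differential $dz^2$. Then $f$ is a limit, locally uniformly with all derivatives, of doubly periodic conformal immersions $\C\to\R^3$ of mean curvature $1$.
\end{quote}

The same is true in $S^3$ for each prescribed mean curvature. In particular, a cmc surface in $\R^3$ is a limit of cmc tori near a given point if and only if that point is not an isolated umbilic.

In the first part of the text we approximate by surfaces of finite type; for periodic Cauchy data, finite type approximation was studied in \cite{kl}. We pass to a holomorphic potential, as in \cite{dpw}, and make it polynomial. Its Riccati equation generalizes the one for the Darboux transforms of a polarized plane curve in \cite{bjmr}. We solve it for large spectral parameter by optimal truncation, a device familiar from averaging theory \cite{ne}. The error decays faster than the frames grow, and this lets us replace the potential by a constant one, of the kind used in \cite{bupe}.

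In the second part we close the surfaces up. Two small handles are added to the spectral curve near the Sym point: the first creates a sign change of a Wronskian, and the second uses it to remove both translational periods. The remaining periods can then be varied freely. The addition of handles along the unit circle goes back to \cite{ekt} and \cite{ja}. The pencil of differentials that we use, its behaviour under the addition of handles and the Whitham type argument of Lemma 3.6 are taken from the approach of \cite{cs1} and \cite{cs2}; we prove the versions that we need.

\section{Approximation by surfaces of finite type}

We identify $\R^3$ with $\su$ so that the cross product is the commutator, hence $|v|^2=4\det v$, and the unit sphere $S^3$ with $SU(2)$. Let $\Lambda$ be the group of smooth maps from the circle $\{\lambda=e^{it}\}$ to $SL(2,\C)$. Let $\Lambda^+$ consist of the loops that extend holomorphically to the unit disc, and $\Lambda^u$ of the $SU(2)$-valued loops that equal $1$ at $\lambda=1$. Multiplication $\Lambda^u\times\Lambda^+\to\Lambda$ is a diffeomorphism, see \cite[Thm 8.1.1]{prse}, and we write $[\Phi]\in\Lambda^u$ for the first factor of $\Phi\in\Lambda$. Limits of maps on an open set $\Omega\subset\C$ are locally uniform with all derivatives, including $t$-derivatives in the case of loops.

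\begin{claim}{Def 2.1}
A smooth map $F:\Omega\to\Lambda^u$ is a \emph{frame} if
\begin{equation}\label{frame}
 F^{-1}dF=(\lambda^{-1}-1)\,\varphi\,dz-(\lambda-1)\,\varphi^*d\bar z,
\end{equation}
where $\varphi:\Omega\to\mathfrak{sl}(2,\C)$ is nilpotent and nowhere zero. Its \emph{Hopf coefficient} $Q$ is defined by $[\varphi_z,\varphi]=Q\varphi$.
\end{claim}

We recall how frames encode cmc surfaces, cf \cite{bo} and \cite{hi}. Integrability of (\ref{frame}) amounts to $\varphi_{\bar z}=[\varphi,\varphi^*]$. The map $f=\partial_tF|_{\lambda=1}$ has $\varphi=if_z$, so it is a conformal immersion with $f_{z\bar z}=if_z\times f_{\bar z}$. Thus $f$ has mean curvature $1$ and Hopf differential $Q\,dz^2$ with respect to the unit normal in the direction of $if_z\times f_{\bar z}$, which we always use. As $F(\lambda_0\lambda)F(\lambda_0)^{-1}$ is again a frame for $|\lambda_0|=1$, the associated surfaces
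\begin{equation}\label{sym}
 \partial_tF\,F^{-1}|_{\lambda=\lambda_0}:\Omega\to\R^3
\end{equation}
are conformal of mean curvature $1$ as well. For $0<\theta<2\pi$ the Lawson correspondent
\begin{equation}\label{lawson}
 F|_{\lambda=e^{i\theta}}:\Omega\to S^3
\end{equation}
is a conformal immersion of mean curvature $\cot\frac\theta2$, and its Hopf differential is a non-zero constant multiple of $Q\,dz^2$.

Conversely, if the components of $\Omega$ are simply connected then all such immersions $f$ arise from (\ref{sym}) with $\lambda_0=1$ resp from (\ref{lawson}). Indeed, put $\varphi=if_z$ resp $\varphi=f^{-1}f_z/(e^{-i\theta}-1)$ and integrate (\ref{frame}) on each component, with an initial loop that reproduces $f$ at one point.

Frames are obtained from holomorphic data, cf \cite{dpw}. Suppose that $\Phi:\Omega\to\Lambda$ is holomorphic and that $\eta=\Phi^{-1}\Phi_z$ extends holomorphically to the unit disc, except for a simple pole at $\lambda=0$ with non-zero nilpotent residue. Write $\Phi=FB$ with $F=[\Phi]$. Then
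\[
 F^{-1}dF=B\eta B^{-1}dz-dB\,B^{-1}
\]
has a pole of the same kind, is $\su$-valued on the circle and vanishes at $\lambda=1$. Hence $F$ is a frame.

To read off its Hopf coefficient put $E_+=\mat0100$ and $E_-=\mat0010$, and suppose that $\eta$ has residue $E_+$. With $B_0=B|_{\lambda=0}$ we have $\varphi=B_0E_+B_0^{-1}$, so that $-Q/2$ is the lower left entry of $B_0^{-1}\partial_zB_0$. The latter matrix differs from the constant term of $\eta$ by an upper triangular matrix. Therefore
\begin{equation}\label{hopf}
 \text{the lower left entry of $\eta$ equals $-Q/2$ at $\lambda=0$.}
\end{equation}

It will be convenient to use a second spectral coordinate $x$, with
\[
 \lambda=\frac{1+ix}{1-ix}.
\]
The unit disc becomes the upper half plane, and $\lambda=0,1$ become $x=i,0$.

\begin{claim}{Def 2.2}
For $g\geq0$ let $V_g$ be the set of polynomials $\xi(x)$ of degree at most $g+1$, with coefficients in $\su$, such that $\xi(i)$ is nilpotent and non-zero. The frame \emph{of finite type} of $\xi\in V_g$ is
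\[
 F_\xi(z):=[\exp zX_\xi],\quad z\in\C,\qquad\text{where}\quad
 X_\xi:=\frac{\xi(x)}{(1+ix)(1-ix)^g}.
\]
\end{claim}

Note that $\lambda X_\xi$ is a polynomial in $\lambda$ and that $F_\xi$ depends continuously on $\xi\in V_g$. If $x_0\in\R$ then $X_{(x-x_0)\xi}$ differs from $\frac{i-x_0}2X_\xi$ by a multiple of $X_\xi$ that is holomorphic in the disc. Hence
\begin{equation}\label{factor}
 F_{(x-x_0)\xi}(z)=F_\xi(\tfrac{i-x_0}2\,z).
\end{equation}

\begin{claim}{Thm 2.3}
Let $\Omega\subset\C$ be open with simply connected components, $0\in\Omega$, and let $F$ be a frame on $\Omega$ with $F(0)=1$ and $Q\equiv-2$. Then $F$ is a limit of frames of finite type.
\end{claim}

The proof occupies the rest of this section. By a \emph{potential} we mean a matrix
\begin{equation}\label{pot}
 \eta=A+\begin{pmatrix}\eta_1&\eta_2\\ \lambda\eta_3&-\eta_1\end{pmatrix},
 \qquad A:=\lambda^{-1}E_++E_-,
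\end{equation}
where the $\eta_j(z,\lambda)$ are entire in $\lambda$. It is \emph{polynomial} if the $\eta_j$ are polynomials in $z$ and $\lambda$.

\begin{claim}{Lemma 2.4}
The frame $F$ of Thm 2.3 is a limit of frames $[\Phi]$, where $\Phi:\C\to\Lambda$ is holomorphic, $\Phi^{-1}\Phi_z$ is a polynomial potential and $\Phi(0)$ is entire in $\lambda$.
\end{claim}

Let $U$ be a component of $\Omega$. The operator $\bar\partial+(1-\lambda)\varphi^*d\bar z$ defines a holomorphic $SL(2,\C)$-bundle over $U\times\C$. On a contractible Stein manifold such a bundle is holomorphically trivial \cite{gr}. Thus there is $B:U\times\C\to SL(2,\C)$, holomorphic in $\lambda$, with $B_{\bar z}=(\lambda-1)\varphi^*B$. Then $\Phi=FB$ is holomorphic in $z$, and
\[
 \eta=\Phi^{-1}\Phi_z=(\lambda^{-1}-1)B^{-1}\varphi B+B^{-1}B_z .
\]
The residue of $\eta$ is holomorphic, nilpotent and nowhere zero. As $U$ is simply connected it is $hE_+h^{-1}$ for a holomorphic $h:U\to SL(2,\C)$: the first column of $h$ is determined up to sign, and a holomorphic vector without zeros can be completed to a unimodular basis. Replacing $B$ by $Bh$ and using (\ref{hopf}) we find that $\eta$ is a potential on $\Omega$. Moreover $\Phi(0)=B(0)$ is entire.

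Now take smoothly bounded closed topological discs $K_1,\dots,K_n$ in different components of $\Omega$, with $0\in K_1$; every compact subset of $\Omega$ lies in the interior of such a union. Truncating Taylor series we may assume that the $\eta_j$ are polynomial in $\lambda$, at the expense of a small change of $\Phi$ on the discs. Join $K_1$ to the other discs by disjoint smooth arcs, to form a contractible compact set $L$ with connected complement.

We shall extend $\eta$ continuously along the arcs, as a potential that is polynomial in $\lambda$, so that the solution along $L$ with initial value $\Phi(0)$ is close to $\Phi$ on every disc. This will prove the lemma. For, by Mergelyan's theorem \cite[Thm 20.5]{ru}, a function that is continuous on $L$ and holomorphic in its interior is a uniform limit of polynomials, and we apply this to the coefficients of the $\eta_j$.

Thus it remains to see that the transports $\Phi(\text{start})^{-1}\Phi(\text{end})$ of potentials along a given arc are dense in $\Lambda$. We may use piecewise constant potentials, since a bounded modification on a set of small length changes the transport little. Let $Y$ be polynomial in $\lambda$ and of the same form as $\eta-A$. On a short subarc whose end points differ by $\delta\in\C$, the potential $A+Y/\delta$ has transport $\exp(\delta A+Y)$, which is close to $\exp Y$. Placing a short subarc with potential $A$ between two much shorter ones with constant diagonal $\pm Y$, we approximate
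\[
 \exp\delta(c\lambda^{-1}E_++c^{-1}E_-)\qquad\text{for any }c\neq0 .
\]
With suitable $c=c(\delta)$ we therefore also approximate $\exp(\tau\lambda^{-1}E_+)$ and $\exp(\tau E_-)$ for any $\tau\in\C$.

The finite products of all these loops form a group. It contains $\mat01{-1}0$ and $\mat0{1/\lambda}{-\lambda}0$ and hence, by conjugation, all $\exp(\tau\lambda^kE_\pm)$ with $k\in\Z$. So its closure contains all unipotent triangular loops. Every loop near $1$ is a product of these and $\Lambda$ is connected, hence the closure is $\Lambda$. Realizing such a product on a short initial piece of the arc, and using the potential $A$ on the rest, we obtain a dense set of transports. This proves Lemma 2.4.

From now on $\eta$ is a polynomial potential and $\lambda=\varepsilon^2$. A row vector $(1,m/\varepsilon)$ spans a solution of $\psi_z=\psi\eta$ if and only if $m$ solves the Riccati equation
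\begin{equation}\label{ric}
 \rho(m):=\varepsilon m_z+2\varepsilon\eta_1m+(1+\varepsilon^2\eta_3)\,m^2-1-\varepsilon^2\eta_2=0.
\end{equation}
If $\eta_1=\eta_3=0$ and $-2\eta_2$ is the Schwarzian derivative of a curve in $\C$, then (\ref{ric}) is equivalent to the equation of \cite{bjmr} for the Darboux transforms of that curve, with polarization $dz^2$ and parameter $1/\lambda$. In general there is no solution that is holomorphic at $\varepsilon=0$, but there are very good approximate ones.

\begin{claim}{Lemma 2.5}
For every $R>0$ there is a constant $C$ such that, for all small $\delta>0$, some polynomial $m(z,\varepsilon)$ satisfies
\[
 |m-1|\leq C|\varepsilon|\quad\text{and}\quad|\rho(m)|\leq C\,2^{-R/(4\delta)}
 \qquad\text{for }|z|\leq R/2,\ |\varepsilon|\leq\delta .
\]
\end{claim}

Put $m_0=1$ and $m_{n+1}=m_n+d_n$ with $d_n=-\rho(m_n)/2$. Then $|d_0|\leq C_0|\varepsilon|$ for $|z|\leq R$ and $|\varepsilon|\leq1$, and
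\[
 d_n=-\tfrac\varepsilon2\,\partial_zd_{n-1}
 +\big\{1-\varepsilon\eta_1-\tfrac12(1+\varepsilon^2\eta_3)(m_n+m_{n-1})\big\}\,d_{n-1}.
\]
We claim that $|d_n|\leq2^{-n}C_0|\varepsilon|$ for $|z|\leq R-2n\delta$ and $|\varepsilon|\leq\delta$. If this holds for all smaller indices then $m_n$ and $m_{n-1}$ are within $2C_0|\varepsilon|$ of $1$. So the brace has modulus at most $\frac14$ once $\delta$ is small, independently of $n$. By Cauchy's estimate on discs of radius $2\delta$ the first term is also at most $\frac14\,2^{1-n}C_0|\varepsilon|$. This gives the claim, and the lemma follows with $m=m_n$ for $n=\lfloor R/(4\delta)\rfloor$.

To prove Thm 2.3 it suffices to approximate $[\Phi]$ on a given disc $|z|<s$, where $\Phi$ is as in Lemma 2.4; note that $\Phi$ is holomorphic in $\lambda\neq0$. Take $m$ from Lemma 2.5 with $R=100s$ and put
\[
 \chi:=\exp\int_0^z\Big(\eta_1+\frac{(1+\varepsilon^2\eta_3)m-1}\varepsilon\Big)dz,
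 \qquad \psi:=e^{z/\varepsilon}\chi\cdot(1,m/\varepsilon).
\]
For $|z|\leq s$ and $|\varepsilon|\leq\delta$ the functions $\chi^{\pm1}$ are holomorphic and bounded independently of $\delta$, and
\begin{equation}\label{res}
 \psi_z-\psi\eta=e^{z/\varepsilon}\chi\cdot(0,\rho(m)/\varepsilon^2).
\end{equation}
Let $G$ be the matrix whose rows are the even parts, with respect to $\varepsilon$, of $\chi\cdot(1,m/\varepsilon)$ and of $\chi\cdot(\varepsilon,m)$. It is holomorphic in $z$ and $\lambda$, including at $\lambda=0$, and
\[
 (1,1/\varepsilon)\,G=\chi\cdot(1,m/\varepsilon),\qquad
 \det G=\chi(\varepsilon)\chi(-\varepsilon)\,\frac{m(\varepsilon)+m(-\varepsilon)}2 .
\]
So $\det G$ is bounded away from zero for $|\lambda|\leq\delta^2$. Since $(1,1/\varepsilon)A=\varepsilon^{-1}(1,1/\varepsilon)$, the matrix $\Psi:=e^{zA}G$ satisfies $(1,1/\varepsilon)\Psi=\psi$ for both square roots $\varepsilon$ of $\lambda$.

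We now estimate on the set
\[
 S:=\{\,|z|\leq s,\ \ \delta^2/4\leq|\lambda|\leq\delta^2\,\},
\]
writing $\lesssim$ for inequalities up to a factor $C\delta^{-C}$ with $C$ independent of $\delta$. Conjugation by $\mathrm{diag}(\varepsilon,1)$ turns $\eta$ into a matrix of norm at most $3/\delta$. Hence Gronwall's inequality and (\ref{res}) give
\[
 |G^{\pm1}|\lesssim1,\qquad|\Phi^{\pm1}|\lesssim e^{3s/\delta},\qquad
 |\Psi_z-\Psi\eta|\lesssim e^{2s/\delta}\,2^{-25s/\delta}.
\]
With $h:=\Phi\,G^{-1}|_{z=0}$, which is holomorphic and invertible for $|\lambda|\leq\delta^2$, we obtain
\[
 |\Phi^{-1}h\Psi-1|=\Big|\Phi^{-1}\Big(\int_0^zh\,(\Psi_z-\Psi\eta)\,\Phi^{-1}dz\Big)\Phi\Big|
 \lesssim e^{11s/\delta}\,2^{-25s/\delta},
\]
and this tends to $0$ with $\delta$.

Here $h\Psi=e^{zX}hG$ with $X:=hAh^{-1}$. The trace free function $\lambda X=\sum X_j\lambda^j$ is holomorphic on a neighbourhood of $|\lambda|\leq\delta^2$, and $X_0$ is nilpotent and non-zero. For $g\geq d$ put
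\[
 \xi:=\sum_{j=0}^d\big\{X_j(1+ix)^j(1-ix)^{g+1-j}-X_j^*(1-ix)^j(1+ix)^{g+1-j}\big\}.
\]
Then $\xi\in V_g$ and $\lambda X_\xi=\sum_{j\leq d}(X_j\lambda^j-X_j^*\lambda^{g+1-j})$. Taking first $d$ and then $g$ large makes $X_\xi$ as close to $X$ on $S$ as we wish. Thus we can choose $\xi$, depending on $\delta$, so that
\[
 T:=\Phi^{-1}e^{zX_\xi}hG\qquad\text{satisfies}\qquad\sup\nolimits_S|T-1|\to0\quad\text{as }\delta\to0 .
\]

On the circle $|\lambda|=\delta^2/2$ the sum of the norms of the Fourier coefficients of $T-1$ is at most $3\sup_S|T-1|$. The inverse function theorem in the Wiener algebra therefore gives a factorization $T=T_-T_+$, holomorphic in $z$. Here $T_+$ is holomorphic and invertible inside this circle, $T_-$ is so outside, $T_-(\infty)=1$, and $T_-\to1$ uniformly as $\delta\to0$. The two expressions
\[
 P:=e^{-zX_\xi}\Phi\,T_-=hG\,T_+^{-1}
\]
show that $P$ is entire in $\lambda$. Further $\det P=\det T_-$ tends to $1$ at $\lambda=\infty$, so $\det P\equiv1$ and $P\in\Lambda^+$. Hence $F_\xi=[\Phi\,T_-]$. As $T_-$ is holomorphic in $z$ and $\lambda$ it converges to $1$ with all derivatives for $|z|<s$ and $|\lambda|=1$. We conclude that $F_\xi\to[\Phi]$, which proves Thm 2.3.

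\section{Constant mean curvature tori}

We turn to the periods of the frames $F_\xi$. Every polynomial in $x$ below comes with a nominal degree; if its actual degree is smaller we count the deficit as a zero at $x=\infty$.

\begin{claim}{Def 3.1}
We call $\xi\in V_g$ \emph{regular} if $\det\xi=(1+x^2)\,a(x)$ has $2g+2$ distinct zeros in $\C$. The set of real polynomials $a$ of degree $2g$ that are positive on $\R$, have simple zeros and satisfy $a(i)\neq0$ is denoted by $\mathcal A_g$.
\end{claim}

Since $\det\xi\geq0$ on $\R$, a regular $\xi$ has $a\in\mathcal A_g$. Given $a\in\mathcal A_g$ we choose disjoint simple arcs $\Gamma_0,\dots,\Gamma_g$, the \emph{cuts}, such that $\Gamma_0$ joins $\pm i$ and the others join the pairs of conjugate zeros of $a$. Each cut is to be symmetric under conjugation and to cross $\R$ once, away from any real points under consideration. Off the cuts we fix a branch of
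\[
 y=\sqrt{(1+x^2)\,a(x)};
\]
it is real on the real axis. The compact Riemann surface of $y$ is the spectral curve.

\begin{claim}{Def \& Lemma 3.2}
The \emph{pencil} $\mathcal B_a$ consists of the real polynomials $b$ of nominal degree $g+1$ for which
\[
 \Theta_b:=\frac{b\,dx}{(1+x^2)\,y}
\]
has zero integral around each cut. It does not depend on the cuts, it depends real analytically on $a$, and $b\mapsto b(i)$ is a real linear isomorphism $\mathcal B_a\to\C$. For $b\in\mathcal B_a$ there is a unique primitive $p$ of $\Theta_b$ off the cuts whose boundary values satisfy
\[
 p_++p_-=c_k\ \text{ on }\Gamma_k,\qquad\text{with constants $c_k$ and }c_0=0 .
\]
The $c_k$ are real and $p$ is real on the real axis.
\end{claim}

The form $\Theta_b$ is holomorphic at $x=\infty$, so its integrals around the cuts add up to zero. They are imaginary by symmetry, hence their vanishing amounts to $g$ real conditions. If these hold there is a primitive that is real on the real axis. As $y$ changes sign across a cut, $p_++p_-$ is constant there, and it is real where the cut meets $\R$. We add a real constant to achieve $c_0=0$.

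It follows that all periods of $\Theta_b$ on the spectral curve are real. Conversely, real periods force the $g$ conditions, so these do not depend on the cuts. If moreover $b(i)=0$ then $\Theta_b$ is a holomorphic differential with real periods and hence vanishes. Thus the $g$ conditions and the value $b(i)$ form an invertible linear system for the $g+2$ coefficients of $b$, which proves the lemma.

Near a zero of $a$ on $\Gamma_k$, resp near $x=\pm i$, the boundary relations give
\begin{equation}\label{local}
 p=\frac{c_k}2+yP\qquad\text{resp}\qquad p=\frac{yP}{1+x^2}
\end{equation}
with holomorphic $P$. In the second case differentiation yields $b(i)=-ia(i)P(i)$.

The periodicity criterion of \cite{hi} and \cite{bo} takes the following form.

\begin{claim}{Lemma 3.3}
Let $\xi\in V_g$ be regular and let $b\in\mathcal B_a$ have $c_1,\dots,c_g\in2\pi\Z$. Then
\[
 F_\xi(z+\gamma)=M\,F_\xi(z)\,(M|_{\lambda=1})^{-1},\quad\text{where}\quad
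 \gamma:=\frac{2^{g-1}i\,b(i)}{a(i)},\quad M:=\cos p+\frac{\sin p}y\,\xi .
\]
\end{claim}

Namely, $M=\exp(p\,\xi/y)$ has no jumps across the cuts and is bounded at the zeros of $a$. So it is holomorphic for $x\neq\pm i$, and it lies in $SU(2)$ for real $x$. By (\ref{local}) and the choice of $\gamma$, the difference $\gamma X_\xi-p\,\xi/y$ is holomorphic at $x=i$. Hence $M_+:=M^{-1}\exp\gamma X_\xi$ lies in $\Lambda^+$. As $M_+$ commutes with $\xi$ we have $\exp(z+\gamma)X_\xi=M\exp(zX_\xi)M_+$, and the claim follows.

For two points $x_1,x_2\in\R\cup\{\infty\}$, finite if they coincide, we collect the \emph{closing data}
\[
 D(b):=\begin{cases}
 (c_1,\dots,c_g,\,p(x_1),\,p(x_2))&\text{if }x_1\neq x_2,\\
 (c_1,\dots,c_g,\,p(x_1),\,p'(x_1))&\text{if }x_1=x_2 .
 \end{cases}
\]
They are real and linear in $b$. Suppose that $D(b)\in(2\pi\Z)^{g+2}$. If $x_1\neq x_2=0$ then $M=1$ at both points, so the surface $F_\xi|_{x=x_1}$ in $S^3$ has period $\gamma$. If $x_1=x_2$ and in addition $p'(x_1)=0$, then $M=1$ and $\partial_tM=0$ at $x_1$, so the surface (\ref{sym}) at $x_1$ has period $\gamma$. Linearly independent $b_1,b_2$ yield linearly independent periods.

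Thus a torus in $\R^3$ requires a real \emph{base point} of the pencil, that is, a common zero of all its elements. We shall create one using the Wronskian $W=b_1'b_2-b_1b_2'$ of a basis. This is a non-zero polynomial, unique up to a constant factor.

\begin{claim}{Lemma 3.4}
Let $\xi\in V_g$ be regular with a pencil free of base points, and let $J$ be an open interval about $x_0\in\R$.

{\rm(i)} If $W(x_0)\neq0$, there are regular $\tilde\xi\in V_{g+1}$ arbitrarily close to $(x-x_0)\xi$ whose pencil has no base point and whose Wronskian changes sign at a point of $J$.

{\rm(ii)} If $W$ changes sign at $x_0$, there are regular $\tilde\xi\in V_{g+1}$ arbitrarily close to $(x-x_0)\xi$ whose pencil has exactly one base point, which is simple and lies in $J$.
\end{claim}

Choose the basis so that $b_2(x_0)\neq0$. Let $\Delta$ be a small closed disc about $x_0$, with $\Delta\cap\R\subset J$, that misses the cuts, the zeros of $b_2$ and all zeros of $W$ other than $x_0$. Choose $v\in\su$ not parallel to $\xi(x)$ for any real $x\in\Delta$. For $\omega$ in a short compact interval $I$ about $x_0$, interior to $\Delta$, and for small $\varepsilon>0$ put
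\[
 \tilde\xi:=(x-\omega)\,\xi+\varepsilon(1+x^2)\,v\in V_{g+1}.
\]
Then
\[
 \det\tilde\xi=(1+x^2)\big((x-\mu)^2+r\big)\,\hat a ,
\]
where $(\hat a,\mu,r)$ depends continuously on $(\omega,\varepsilon)$ and tends to $(a,\omega,0)$ as $\varepsilon\to0$, uniformly in $\omega$. By the choice of $v$ the polynomial $\tilde\xi$ has no real zero in $\Delta$. Hence $r>0$ and $\tilde\xi$ is regular.

We regard $(\hat a,\mu,r)$ as independent variables and now write $y$, $b_j$, $p_j$ and $W$ for the objects belonging to $\hat a$, keeping $b_j(i)$ fixed. The new square root is $yw$, where
\[
 w=(x-\mu)\sqrt{1+r/(x-\mu)^2},
\]
and the new cut joins $\mu\pm i\sqrt r$. A basis $\tilde b_1,\tilde b_2$ of the new pencil is determined by $\tilde b_j(i)=(i-\mu)b_j(i)$ and by the vanishing of the integrals of
\[
 \beta_j\,\frac{dx}w,\qquad\beta_j:=\frac{\tilde b_j}{(1+x^2)\,y},
\]
around $\Gamma_1,\dots,\Gamma_g$ and along $\partial\Delta$. This linear system is analytic in $(\hat a,\mu,r)$, including at $r=0$. There the last condition reads $\tilde b_j(\mu)=0$, and the unique solution is $\tilde b_j=(x-\mu)b_j$. So the solution is analytic too, and $\beta_j=(x-\mu)p_j'+O(r)$ on $\Delta$.

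Using $1/w=(x-\mu)^{-1}-\frac r2(x-\mu)^{-3}+O(r^2)$ on $\partial\Delta$, the last condition gives
\[
 \beta_j(\mu)=\tfrac r4\,\beta_j''(\mu)+O(r^2)=\tfrac r2\,p_j''(\mu)+O(r^2).
\]
For small $r$ the function $\beta_2$ has exactly one zero $x_*$ in $\Delta$. It is real and simple, and
\[
 x_*=\mu-\frac{r\,p_2''(\mu)}{2p_2'(\mu)}+O(r^2).
\]
Consequently
\begin{equation}\label{key}
 \beta_1(x_*)\,\beta_2'(x_*)=\tfrac r2\,(p_1''p_2'-p_1'p_2'')(\mu)+O(r^2)
 =\frac r2\,\frac{W}{(1+x^2)^2y^2}\Big|_{x=\mu}+O(r^2),
\end{equation}
uniformly in $\omega\in I$. Outside $\Delta$ the new pencil has no base point for small $\varepsilon$, since the old one has none. So $x_*$ is the only possible base point.

In case (i) take $\omega=x_0$. By (\ref{key}) we have $\beta_1(x_*)\neq0$, so there is no base point. On $\Delta\cap\R$ the new Wronskian is a positive multiple of $\beta_1'\beta_2-\beta_1\beta_2'$. By (\ref{key}) its sign at $x_*$ is opposite to that of $W(x_0)$. At the ends of $I$ it is close to $(x-x_0)^2W$ and has the sign of $W(x_0)$. This proves (i).

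In case (ii) fix a small $\varepsilon$. The left hand side of (\ref{key}) is continuous in $\omega$ and has opposite signs at the two ends of $I$. So $\beta_1(x_*)=0$ for some $\omega\in I$. As $I$ can be taken arbitrarily short, this proves (ii).

The hypothesis of Lemma 3.4 is generic:

\begin{claim}{Lemma 3.5}
The map $\xi\mapsto a$ from the regular elements of $V_g$ to $\mathcal A_g$ is open, and the regular $\xi$ whose pencil has no base point are dense in $V_g$.
\end{claim}

The three components of a regular $\xi$ have no common zero on the Riemann sphere, so $\xi$ defines an algebraic curve in the complex projective plane. Projecting from a real point off this curve we find two real linear combinations of the components that have no common zero. By Sylvester's resultant theorem their multiples, with real factors of degree at most $g+1$, span all real polynomials of degree at most $2g+2$. As $\det$ is a definite quadratic form on $\su$, this says that $\xi\mapsto\det\xi$ is a submersion at $\xi$, on the space of all $\su$-valued polynomials of degree at most $g+1$. Its restriction to the preimage of the multiples of $1+x^2$ is then a submersion as well. This gives the first claim.

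If $e_1,e_2$ are orthonormal then $e_1+xe_2\in V_0$ is regular, with pencil spanned by $1$ and $x$. Lemma 3.4 (i) then provides, for every $g$, a regular element whose pencil has no base point.

Now $V_g$ is a connected real analytic manifold, being the preimage of the non-zero nilpotent matrices under the linear surjection $\xi\mapsto\xi(i)$. So the regular elements are dense in it. Likewise $\mathcal A_g$ is connected, as $a$ is given by its leading coefficient and $g$ distinct points of a punctured half plane. The resultant of the basis with $b_1(i)=1$ and $b_2(i)=i$ is analytic on $\mathcal A_g$ and not identically zero, so it is non-zero on a dense set. The preimage of a dense set under an open map is dense, which gives the second claim.

Once there is a single base point, the closing data can be varied at will.

\begin{claim}{Lemma 3.6}
Suppose that $\mathcal B_a$ has exactly one base point $x_*$, which is real and simple, and let $b_1,b_2$ be a basis. Then, for any $x_1,x_2$ as above, the map
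\[
 (a,b_1,b_2)\mapsto(D(b_1),D(b_2))\in\R^{2g+4}
\]
is a local diffeomorphism at this triple. Its domain is the $(2g+4)$-dimensional manifold of all triples with $b_j\in\mathcal B_a$ and a fixed leading coefficient of $a$.
\end{claim}

Let a dot denote the derivative, at fixed $x$, along a vector in the kernel of the differential. As the constants $c_k$ of both $b_j$ are stationary, $\dot p_j$ changes sign across the cuts, and so does $y$. Hence $q_j:=y\,\dot p_j$ is single valued. By (\ref{local}) it is holomorphic at the branch points, since $y\dot y$ is a polynomial. As $\dot p_j$ is holomorphic at $x=\infty$, it follows that $q_j$ is a polynomial of nominal degree $g+1$. Stationarity of the last two closing data says that $q_j$ vanishes at $x_1$ and $x_2$, and to second order if these coincide.

At a zero of $a$, (\ref{local}) gives
\[
 q_j=y\dot y\,P_j\qquad\text{and}\qquad b_j=(1+x^2)\,yy'P_j .
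\]
So the polynomial $q_1b_2-q_2b_1$, of nominal degree $2g+2$, vanishes at the $2g$ zeros of $a$. Counting multiplicities, it has the three further zeros $x_1$, $x_2$ and $x_*$. Hence it vanishes identically.

The polynomials $b_j/(x-x_*)$ have nominal degree $g$ and no common zero. Therefore $q_j=\ell\,b_j/(x-x_*)$ with one polynomial $\ell$ of nominal degree $1$. This $\ell$ has the two zeros $x_1$ and $x_2$, so $\ell=0$ and $\dot p_j=0$.

Differentiating with respect to $x$ we get $2a\,\dot b_j=\dot a\,b_j$. No zero of $a$ is a base point, so $\dot a$ vanishes at all $2g$ zeros of $a$. As its degree is less than $2g$ we conclude that $\dot a=0$ and $\dot b_j=0$. Thus the differential is injective, and the lemma follows from the inverse function theorem.

We can now prove the result stated in the introduction.

\begin{claim}{Thm 3.7}
Let $\Omega\subset\C$ be an open set whose components are simply connected. Let $f$ be a conformal immersion of $\Omega$, either into $\R^3$ with mean curvature $H=1$ or into $S^3$ with any constant mean curvature $H$, whose Hopf differential is a non-zero constant multiple of $dz^2$. Then there are conformal immersions $f_n$ of $\C$ into the same space, each of constant mean curvature $H$ and periodic under a lattice, such that $f_n\to f$ on $\Omega$, locally uniformly with all derivatives.
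\end{claim}

After an affine change of $z$ and a motion of the ambient space, $f$ comes from a frame $F$ with $F(0)=1$ and $Q\equiv-2$. It does so via (\ref{sym}) with $\lambda_0=1$ resp via (\ref{lawson}). By Thm 2.3 and Lemma 3.5 it suffices to treat $F=F_\xi$, where $\xi$ is regular and its pencil has no base point.

Choose $x_0$ near $0$ with $W(x_0)\neq0$. Apply Lemma 3.4 (i), and then Lemma 3.4 (ii) at the sign change just created. This yields a regular $\tilde\xi\in V_{g+2}$ whose pencil has exactly one base point $x_*$, which is simple and as close to $0$ as we wish. By (\ref{factor}) there is $\kappa\neq0$ such that $F_{\tilde\xi}(\kappa z)$ is as close as we wish to $F_\xi(z)$ on a given compact set.

In the case of $\R^3$ put $x_1=x_2=x_*$; then the last closing datum vanishes for both $b_1$ and $b_2$. In the case of $S^3$ let $x_1$ correspond to $\lambda=e^{i\theta}$ and put $x_2=0$. By Lemma 3.6, an arbitrarily small change of $(a,b_1,b_2)$ makes all closing data rational multiples of $\pi$, and in the case of $\R^3$ we can keep the last ones equal to zero. By Lemma 3.5 the new polynomial $a$ belongs to an arbitrarily small perturbation $\xi'$ of $\tilde\xi$. Multiplying $b_1$ and $b_2$ by a positive integer moves their closing data into $2\pi\Z$.

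By Lemma 3.3 and the remarks following it, the surface obtained from $F_{\xi'}(\kappa z)$ by (\ref{sym}) at $x_*$, resp by (\ref{lawson}), has two linearly independent periods. It has mean curvature $H$. It is close to $f$, since the frames are close together with their $t$-derivatives and $x_*$ is close to $0$. Exhausting $\Omega$ by compact sets completes the proof of Thm 3.7.

Since $\Omega$ need not be connected, several patches can be treated at once, and we obtain a complete local characterization.

\begin{claim}{Cor 3.8}
Let finitely many surfaces of mean curvature $1$ be given in arbitrary positions in $\R^3$, each with a marked point. There is one sequence of tori of mean curvature $1$ that approximates neighbourhoods of all marked points, with all derivatives, if and only if none of these points is an isolated umbilic.
\end{claim}

Near a non-umbilic point there is a conformal coordinate in which the Hopf differential is $dz^2$. We translate the coordinate discs of the different points so that they become disjoint, and apply Thm 3.7. Near a non-isolated umbilic the surface is spherical. A small spherical patch is a limit of simply connected patches of unduloids, whose Hopf differentials are constant in rotational conformal coordinates, so a diagonal argument applies. Conversely, an isolated umbilic of a cmc surface has negative index and therefore persists under $C^2$-small perturbations, whereas cmc tori have no umbilics.

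Letting the mean curvature tend to zero we also recover minimal surfaces. Limits of this kind were studied by Carberry, Klein and Schmidt \cite{cks} for surfaces of finite type.

\begin{claim}{Cor 3.9}
Let $\Omega$ be as in Thm 3.7. Every conformal minimal immersion $f:\Omega\to\R^3$ with Hopf differential $dz^2$ is a limit of cmc tori whose mean curvatures tend to $0$.
\end{claim}

Here $\varphi=if_z$ is holomorphic and nilpotent with $[\varphi_z,\varphi]=\varphi$, and $f=-i(\zeta+\zeta^*)$ for a holomorphic $\zeta$ with $\zeta_z=\varphi$. For small $H>0$ solve
\[
 \Phi_z=H(\lambda^{-1}-1)\,\Phi\varphi ,
\]
with initial value $\exp H(\lambda^{-1}-1)\zeta$ at one point of each component. Gauging the residue to $E_+$ as in the proof of Lemma 2.4 and using (\ref{hopf}), we see that the frame $F=[\Phi]$ has Hopf coefficient $H$. Moreover
\[
 F=1+H\big((\lambda^{-1}-1)\,\zeta-(\lambda-1)\,\zeta^*\big)+O(H^2).
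\]
So the surfaces $H^{-1}\partial_tF|_{\lambda=1}$, of mean curvature $H$, converge to $f$ as $H\to0$. Each of them is a limit of tori by Thm 3.7, and the corollary follows.

Our arguments leave open the corresponding statements for hyperbolic space and for the semi-discrete cmc surfaces of \cite{bjmr}. They also do not decide whether patches with isolated umbilics are limits of closed cmc surfaces of higher genus.

\end{document}
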